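\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\proof}{\noindent{\bf Proof. }}
\newcommand{\qed}{\hfill$\Box$\medskip}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\g}{\mathfrak g}
\newcommand{\ab}{\mathfrak a}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title{On domains with $C^1$ boundary and quotients of finite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small Abstract. We prove that a bounded domain in $\C^n$ with $C^1$ boundary which covers a complete K\"ahler manifold of finite volume is biholomorphic to the ball. This settles a conjecture of Zimmer, stated for boundaries of class $C^{1,1}$.}

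\medskip

MSC: 32M05, 32Q30.

Key words: automorphism group, quotient of finite volume, complex disc, totally real orbit, Hopf lemma, bounded symmetric domain.

\section{Introduction}

The theorem of B.~Wong \cite{Wo} and J.-P.~Rosay \cite{Ro} implies that a bounded domain with $C^2$ boundary which covers a compact manifold is biholomorphic to the ball. Answering a question of Yau, A.~Zimmer \cite{Z1} replaced compactness of the quotient by finiteness of its volume. He did this for pseudoconvex domains with $C^2$ boundary and for convex domains with $C^{1,\varepsilon}$ boundary. In the $C^2$ case the proofs start from a strictly pseudoconvex boundary point. In \cite{Z2} Zimmer treated compact quotients of domains with $C^{1,1}$ boundary by a global argument. It rests on the splitting theorem of A.~Nadel \cite{Na} and S.~Frankel \cite{Fr2} for compact manifolds with ample canonical bundle. He conjectured in \cite[Section 1.1]{Z2} that a bounded pseudoconvex domain with $C^{1,1}$ boundary is still a ball when the quotient only has finite Bergman, K\"ahler--Einstein or Kobayashi--Eisenman volume. As far as I know, this conjecture has remained open. Other results on quotients of finite volume are due to K.~Liu and Y.~Wu \cite{LW} and, for piecewise smooth boundaries, to X.~Pu and L.~Wang \cite{PW}.

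We prove the conjecture in a stronger form.

\begin{thm}
\label{Main}
Let $\Omega\subset\C^n$ be a bounded domain with boundary of class $C^1$, and let $\Gamma\subset\Aut(\Omega)$ be a discrete group acting freely. If $\Gamma\backslash\Omega$ admits a complete K\"ahler metric of finite volume, then $\Omega$ is biholomorphic to the unit ball.
\end{thm}

\begin{cor}
\label{Cor}
Let $\Omega\subset\C^n$ be a bounded domain with boundary of class $C^1$, and let $\Gamma\subset\Aut(\Omega)$ be a discrete group acting freely. Then $\Omega$ is biholomorphic to the unit ball in each of the following cases:
\begin{itemize}
\item[(a)] $\Omega$ is pseudoconvex and $\Gamma\backslash\Omega$ has finite volume for the Bergman metric, the K\"ahler--Einstein metric, or the Kobayashi--Eisenman measure;
\item[(b)] $\Gamma\backslash\Omega$ is quasi-projective.
\end{itemize}
\end{cor}

The bidisc shows that $C^1$ cannot be replaced by Lipschitz.

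Our method has some resemblance to the work of A.~Sukhov \cite{Su} on the boundary regularity of proper holomorphic mappings. To avoid differentiating a manifold of class $C^1$ twice, he fills a wedge by complex discs glued to its totally real edge along an arc. He shows that this family is stable under rescaling to a flat model, and he applies the Hopf lemma with a constant which is uniform in the family. Each of these three steps has an analogue here. Discs glued to totally real orbits show that $\Aut(\Omega)$ has a semisimple Lie algebra. The stability of discs near the boundary, under rescaling by automorphisms, produces enough one-parameter groups to make $\Omega$ symmetric. The uniform Hopf lemma shows that the rank is one. All our discs are explicit, so the nonlinear Bishop equation of \cite{Su} is not needed.

The general plan (one-parameter groups, semisimplicity, splitting) is that of \cite{Fr1,Na,Fr2,Z2}, but no theorem on compact quotients is used. For finite K\"ahler--Einstein volume, semisimplicity was proved in \cite{LW}. The idea of determining the rank on the diagonal of a maximal polydisc is taken from \cite{Z2}. Other borrowed ideas are credited where they occur.

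\section{Terminology and notations}

We denote by $\D$ the unit disc and by $\HH$ the half-plane $\{\re s>0\}$. Convergence of holomorphic maps is always locally uniform.

Throughout, $\Omega\subset\C^n$ is a bounded pseudoconvex domain with $C^1$ boundary $b\Omega$. In Theorem \ref{Main} pseudoconvexity is automatic, because a domain with $C^1$ boundary and a complete K\"ahler metric is pseudoconvex \cite{Oh1}. By \cite{KR} there is a continuous function $\rho$ on $\overline\Omega$ which is negative and plurisubharmonic on $\Omega$ and vanishes on $b\Omega$. The maximum principle gives the following property.

\begin{itemize}
\item[(T)] Suppose that holomorphic maps into $\Omega$, defined on open sets which exhaust a connected manifold, converge. Then the limit takes all its values in $\Omega$, or all its values in $b\Omega$.
\end{itemize}

Let $\theta$ be a $C^1$ defining function of $\Omega$, and put $\nu_p=\partial\theta(p)$ for $p\in b\Omega$. A vector $v$ is {\it inward} at $p$ if $\re\nu_p(v)<0$. In that case there are a neighborhood $O$ of $p$ and $t_0>0$ such that
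\begin{equation}
\label{inward}
z+tv\in\Omega\quad\mbox{for } z\in O\cap\Omega,\ 0\le t\le t_0 .
\end{equation}

A holomorphic vector field $X$ on a manifold is {\it semicomplete} if all solutions of $\dot z=X(z)$ exist for all $t\ge0$. It is {\it complete} if $X$ and $-X$ are semicomplete. On a submanifold of $\Omega$, the fields $X$ and $iX$ can both be complete only if $X=0$, by the Liouville theorem.

We use the theorems of H.~Cartan \cite{Nar}. The group $\Aut(\Omega)$ is a Lie group acting properly on $\Omega$. Its Lie algebra $\g$ consists of the complete fields. A limit of automorphisms which takes a value in $\Omega$ is an automorphism. Let $\mathcal S$ be the set of semicomplete fields on $\Omega$.

\begin{lemma}
\label{Semi}
(a) Let $X$ be a holomorphic vector field on a domain $W\subset\Omega$. Suppose that for $0\le t\le\varepsilon$ there are holomorphic maps $\Phi_t:W\to W$ which agree with the flow of $X$ on a fixed ball. Then $X$ is semicomplete on $W$.

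(b) The set $\mathcal S$ is a closed convex cone.
\end{lemma}
\proof (a) By Vitali's theorem $\Phi_t$ depends continuously on $t$. The identity $\Phi_t(z)=z+\int_0^tX(\Phi_s(z))ds$ holds on the ball, hence on $W$. So all integral curves exist on the same interval $[0,\varepsilon]$.

(b) Let $X_j\in\mathcal S$ converge to $X$. For small $t$, the flows of $X_j$ converge on a small ball to the flow of $X$. By Vitali's theorem and (T) they converge on $\Omega$ to self-maps of $\Omega$, and (a) applies. If $\Phi_t$ and $\Phi'_t$ are the flows of $X,X'\in\mathcal S$, the same argument applied to the iterates $(\Phi_{t/j}\circ\Phi'_{t/j})^j$ gives $X+X'\in\mathcal S$. \qed

Consequently
$$\mathcal C=\{\xi\in\g:\ i\xi\in\mathcal S\}$$
is a closed convex cone invariant under $\Aut(\Omega)$. It is {\it pointed}, that is, $\mathcal C\cap(-\mathcal C)=\{0\}$.

The group $\Gamma$ enters the proof only through the following Liouville property.

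\begin{itemize}
\item[(L)] Let $H$ be a subgroup of finite index in $\Aut(\Omega)$. Let $V:\Omega\to(0,\infty]$ be plurisuperharmonic, $V\not\equiv\infty$, and suppose that $V\circ\gamma$ is a constant multiple of $V$ for every $\gamma\in H$. Then $V$ is constant.
\end{itemize}

\begin{lemma}
\label{Liou}
The hypotheses of Theorem \ref{Main} imply (L).
\end{lemma}
\proof The manifold $N=(\Gamma\cap H)\backslash\Omega$ is a finite cover of $\Gamma\backslash\Omega$, so it has a complete K\"ahler metric of finite volume. Lift the metric to $\Omega$ and put $u=\log V$. If $V$ is smooth, then $\Delta u+|\nabla u|^2=\Delta V/V\le0$, whence
\begin{equation}
\label{Cacc}
\int\psi|\nabla u|^2\le\int\nabla\psi\cdot\nabla u
\end{equation}
for every Lipschitz function $\psi\ge0$ with compact support. In general we regularize $V$ locally by convolution. Taking $\psi=\chi^2$ in (\ref{Cacc}) bounds the local $L^2$ norms of the gradients. Thus $u\in W^{1,2}_{loc}$, and (\ref{Cacc}) passes to the limit.

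The form $du$ descends to $N$, so by a partition of unity (\ref{Cacc}) holds on $N$. It gives $\int_N\chi^2|\nabla u|^2\le4\int_N|\nabla\chi|^2$. By completeness we can take $\chi=1$ on a ball of radius $R$, with $|\nabla\chi|\le1/R$. Letting $R\to\infty$ we get $du=0$. \qed

The next lemma goes back to V.~Lin's work on Liouville coverings \cite{Li}.

\begin{lemma}
\label{Sup}
Assume (L). Let $H\subset\Aut(\Omega)$ have finite index, and let $\Psi$ be a bounded holomorphic map from $\Omega$ to a Hilbert space. For every $z\in\Omega$ there are $\gamma_j\in H$ with $|\Psi(\gamma_jz)|\to\sup_\Omega|\Psi|$. If the maps $\Psi\circ\gamma_j$ converge, their limit is constant.
\end{lemma}
\proof The function $\sup_{\gamma\in H}|\Psi\circ\gamma|$ is continuous by the Cauchy estimates. It is bounded, plurisubharmonic and $H$-invariant, so it is constant by (L). The constant is $\sup_\Omega|\Psi|$. The last assertion follows from the maximum principle, since Hilbert norms are strictly convex. \qed

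\section{Families of complex discs}

\subsection{Discs glued to the orbits of an abelian group}

Let $\ab\subset\g$ be an abelian subalgebra of dimension $k\ge1$. For $z\in\Omega$, let $E(z)$ be the set of $\eta\in\ab$ such that the integral curve of $i\eta$ starting at $z$ exists for $0\le t\le1$. The set $\{(z,\eta):\eta\in E(z)\}$ is open, and $E(z)$ is star-shaped about $0$.

Let $w=\xi+i\eta$ with $\xi,\eta\in\ab$. Since $\xi$ is complete and commutes with $\eta$, the integral curve of $w$ from $z$ exists for $0\le t\le1$ exactly when $\eta\in E(z)$. We denote its endpoint by $e^wz$. This point depends holomorphically on $(z,w)$, and its derivative in the direction $w'\in\ab+i\ab$ is $w'(e^wz)$.

Let $T$ be the Hilbert transform on $b\D$, so that $\psi+iT\psi$ extends holomorphically to $\D$ and $T\psi$ has mean zero.

\begin{lemma}
\label{Glue}
Let $z:\overline\D\to\Omega$ be a complex affine map. Let $\psi_1,\dots,\psi_m:b\D\to[0,1]$ be smooth functions with disjoint supports and with mean values $t_1,\dots,t_m$. If $\eta_l\in E(z(\zeta))$ for all $\zeta\in\operatorname{supp}\psi_l$, then $\sum t_l\eta_l\in E(z(0))$.
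\end{lemma}
\proof The function $w=\sum(-T\psi_l+i\psi_l)\eta_l$ extends holomorphically to $\D$, continuously up to $b\D$, and $w(0)=i\sum t_l\eta_l$. Consider the discs
\begin{equation}
\label{discs}
\zeta\mapsto e^{tw(\zeta)}z(\zeta),\qquad 0\le t\le1 .
\end{equation}
They are defined on $\overline\D$ for small $t$. On $b\D$ they are defined for all $t\in[0,1]$, and these boundary values lie in a compact set $\{\rho\le-c\}$. By the maximum principle the whole disc lies in this set as long as it is defined. Hence the integral curves (\ref{discs}) continue up to $t=1$ for all $\zeta\in\overline\D$. Take $\zeta=0$. \qed

When $z$ is constant, the discs (\ref{discs}) are glued to the orbit $\exp(\ab)z$ along the arcs where all $\psi_l$ vanish. They resemble the flat discs of \cite[Section 3.2]{Su}, carried into $\Omega$ by the group. The next proof is in the spirit of Kiselman's minimum principle and of Berndtsson's complex Pr\'ekopa theorem \cite{Be}.

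\begin{prop}
\label{Semisimple}
If (L) holds, then $\g$ is semisimple (possibly zero).
\end{prop}
\proof Otherwise let $\ab$ be the last nonzero term of the derived series of the radical. It is abelian and invariant under $\Aut(\Omega)$.

The sets $E(z)$ are convex. Indeed, if $\eta_1,\eta_2\in E(z)$, then $(1+\varepsilon)\eta_l\in E(z)$ for small $\varepsilon>0$. Apply Lemma \ref{Glue} to the constant disc and these two vectors, with $t_1=s/(1+\varepsilon)$ and $t_2=(1-s)/(1+\varepsilon)$.

Next, if $\eta\in E(z)$ and $z'=e^{i\eta}z$, then
\begin{equation}
\label{transl}
E(z')=E(z)-\eta .
\end{equation}
For $\eta'\in E(z)$, the path $e^{i(\eta+s(\eta'-\eta))}z$, $0\le s\le1$, is an integral curve of $i(\eta'-\eta)$ starting at $z'$. This gives one inclusion, and the other follows by exchanging $z$ and $z'$.

Fix a Lebesgue measure on $\ab$ and put
$$S(z)=E(z)\cap(-E(z)),\qquad V(z)=(\vol S(z))^{1/k}\in(0,\infty].$$
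The function $V$ is lower semicontinuous. Since $E(\gamma z)=\gamma_*E(z)$, the function $V\circ\gamma$ is a constant multiple of $V$ for each $\gamma\in\Aut(\Omega)$.

Let $z:\overline\D\to\Omega$ be affine, and let $\beta<V\circ z$ be a continuous function on $b\D$. We can divide $b\D$ into finitely many arcs $I_l$ and find nonempty compact sets $Q_l\subset\ab$ such that $Q_l\subset S(z(\zeta))$ and $(\vol Q_l)^{1/k}\ge\beta(\zeta)$ for $\zeta\in I_l$. If $\psi_l$ is supported inside $I_l$, Lemma \ref{Glue} gives $\sum t_lQ_l\subset S(z(0))$. By the Brunn--Minkowski inequality,
$$V(z(0))\ge\sum t_l(\vol Q_l)^{1/k}.$$
Letting $\psi_l$ tend to the indicator function of $I_l$, we see that $V(z(0))$ is at least the mean of $\beta$. Thus $V$ is plurisuperharmonic.

The closure of $\exp\ab$ is a connected abelian Lie group, so it has only countably many compact subgroups. Each nontrivial one fixes a proper analytic subset. Hence some point $z_0$ has trivial stabilizer in this group. The open convex set $E=E(z_0)$ contains no line. Otherwise it would contain a line $\mathbb R\eta$ through $0$, the entire curve $\zeta\mapsto e^{\zeta\eta}z_0$ would be constant, and $\eta$ would vanish at $z_0$. So $S(z_0)$ is bounded and $V(z_0)<\infty$.

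Now let $\eta\in E$ tend to a boundary point of $E$. By (\ref{transl}), $S(e^{i\eta}z_0)=(E-\eta)\cap(\eta-E)$. These sets are uniformly bounded because $E$ contains no line, and they lie in slabs whose width tends to zero. Hence $V(e^{i\eta}z_0)\to0$. So $V$ is not constant, which contradicts (L). \qed

\subsection{Discs near the boundary and their stability}

Suppose that $\nu_p(v)=-1$. Then $\lambda v$ is inward at $p$ for every $\lambda\in\HH$. So the flat discs $\lambda\mapsto z+\lambda v$, taken over a small sector of any opening less than $\pi$, stay in $\Omega$ for all $z\in\Omega$ near $p$. We rescale them by automorphisms. For $\gamma\in\Aut(\Omega)$, let $\gamma^*v=(d\gamma)^{-1}v$ be the pullback of the constant field $v$.

\begin{lemma}
\label{Stab}
Let $\gamma_j\in\Aut(\Omega)$ converge to a map $\gamma_\infty:\Omega\to b\Omega$. Let $v$ and $O$ satisfy (\ref{inward}), and let $W\subset\Omega$ be a domain with $\gamma_\infty(W)\subset O$. Suppose that $m_j\to\infty$ and that the fields $Y_j=\gamma_j^*v/m_j$ are uniformly bounded on a closed ball $Q_0\subset W$. Then a subsequence of $Y_j$ converges on $W$ to a field $Y$. This field is semicomplete on $W$ in each of the following cases:
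\begin{itemize}
\item[(i)] $W=\Omega$;
\item[(ii)] $\Omega$ is identified with a product $D\times M$, $W=U\times M$, and $Y$ is tangent to the slices $\{x\}\times M$.
\end{itemize}
\end{lemma}
\proof The flow of $Y_j$ is $\Phi^j_t(z)=\gamma_j^{-1}(\gamma_j(z)+tv/m_j)$. On any given compact subset of $W$ it is defined for $0\le t\le1$ once $j$ is large. Let $Q_1$ be the ball concentric with $Q_0$ and of half the radius. There is $\varepsilon_0>0$ such that $\Phi^j_t(Q_1)\subset Q_0$ and $|\Phi^j_t-\id|\le Ct$ on $Q_1$ for $t\le\varepsilon_0$.

If $j\to\infty$ and $t\to0$, then $\Phi^j_t\to\id$ on $Q_1$, hence on $W$ by Vitali's theorem. So for each compact $Q\subset W$ there is $\varepsilon>0$ such that $\|d\Phi^j_t-I\|\le1/2$ on $Q$ for $t\le\varepsilon$ and large $j$. Following Cartan, we write
$$\Phi^j_\varepsilon(z)-z=\Big(\int_0^\varepsilon d\Phi^j_t(z)\,dt\Big)Y_j(z).$$
It follows that $|Y_j|\le2\operatorname{diam}(\Omega)/\varepsilon$ on $Q$, and a subsequence converges on $W$.

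Along this subsequence, and for $t\le\varepsilon_0$, the maps $\Phi^j_t$ converge on $Q_1$ to the flow of $Y$. By Vitali's theorem and (T) they converge on $W$ to maps $\Phi_t:W\to\Omega$. In case (ii), $\Phi_t$ preserves the first coordinate on $Q_1$, hence on $W$. In both cases $\Phi_t(W)\subset W$, and Lemma \ref{Semi} applies. \qed

\subsection{The Hopf lemma for a family of discs}

\begin{lemma}
\label{Hopf}
Let $\varphi:\D\to\Omega$ and $g:\Omega\to\D$ be holomorphic, with $g\circ\varphi=\id$. For almost every $x\in b\D$, the disc $\varphi$ has a nontangential limit $p\in b\Omega$ at $x$ and the following holds. For each vector $u$ inward at $p$, there is a holomorphic map $\chi:\HH\to\D$, with $\chi(s)=x(1-s+o(s))$ as $s\to0$ nontangentially, such that the discs $\varphi\circ\chi+tu$ lie in $\Omega$ for all small $t\ge0$, and
\begin{equation}
\label{hopf}
\liminf_{\varepsilon,\,t\to0+}\ \varepsilon^{-1}\re\big(1-\overline x\,g(\varphi(\chi(\varepsilon s))+tu)\big)\ge\re s,\qquad s\in\HH .
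\end{equation}
\end{lemma}
\proof The disc $\varphi$ is bounded and proper, so it has nontangential limits in $b\Omega$ almost everywhere. We use Privalov's construction \cite[Chapter 6]{Po}. By Egorov's theorem, there are compact sets $P\subset b\D$, with complement of arbitrarily small measure, on which the convergence in Stolz domains of a fixed shape is uniform. The union $\Pi$ of these Stolz domains, with vertices in $P$, is a Jordan domain with rectifiable boundary, and $\varphi$ extends continuously to $\overline\Pi$.

Let $\chi_0:\D\to\Pi$ be a Riemann map. By the theorem of F. and M.~Riesz, for almost every $x\in P$ it has a finite nonzero angular derivative at $y=\chi_0^{-1}(x)$. Fix such a point $x$, and choose $O$ as in (\ref{inward}) for $u$ and $p$. The map $\varphi\circ\chi_0$ sends a small disc internally tangent to $b\D$ at $y$ into $O$. Parametrize this disc by $\HH$ so that $0$ corresponds to $y$, and compose with $\chi_0$. By the Julia--Carath\'eodory theorem, a positive dilation of $\HH$ turns the result into a map $\chi$ with the stated expansion.

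The functions $w_t=\re(1-\overline x\,g(\varphi\circ\chi+tu))$ are positive and harmonic on $\HH$. Harnack's inequality gives the Hopf lemma in the explicit form
$$w_t(s)\ge w_t(s_0)\,\frac{s_0\re s}{|s+s_0|^2},\qquad s\in\HH,\ s_0>0 .$$
Since $w_t(s_0)\to w_0(s_0)$ as $t\to0$, the left side of (\ref{hopf}) is at least $w_0(s_0)\re s/s_0$. Finally, $w_0(s_0)/s_0\to1$ as $s_0\to0$. \qed

\section{Proof of Theorem \ref{Main}}

We assume (L), so $\g$ is semisimple. Let $\g_1$ be the sum of the simple ideals of $\g$ which contain a nonzero element of $\mathcal C$, and let $\g_2$ be the sum of the others. Let $G_1$ be the connected group with Lie algebra $\g_1$. It is closed, being the identity component of the centralizer of $\g_2$ in $\Aut(\Omega)$. Let $L$ be the centralizer of $G_1$ in $\Aut(\Omega)$. The group $H=G_1L$ consists of the automorphisms acting on $\g_1$ by inner automorphisms, so it has finite index in $\Aut(\Omega)$.

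We have
\begin{equation}
\label{g2}
\mathcal C\cap\g_2=\{0\}.
\end{equation}
Indeed, let $0\ne\xi\in\mathcal C\cap\g_2$. Suppose that $\xi$ has a nonzero component in a noncompact simple ideal. The adjoint group of this ideal moves that component to infinity and fixes the others. After normalizing, we obtain in the limit a nonzero element of $\mathcal C$ in this ideal, contrary to the definition of $\g_2$. So $\xi$ lies in the sum of the compact simple ideals. Its average over the corresponding compact group is then zero, which is impossible in a pointed cone.

\subsection{The splitting}

\begin{prop}
\label{Split}
There are a bounded symmetric domain $D$ (a point if $\g_1=0$), a connected manifold $M$ and a biholomorphism $F:D\times M\to\Omega$ such that $G_1$ acts only on the first factor and $L$ acts only on the second.
\end{prop}
\proof We may assume $\g_1\neq0$. The standard facts on symmetric spaces used below are in \cite{He}.

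{\it Step 1: the centre of $G_1$ is trivial.} A central element $c$ commutes with $H$. Apply Lemma \ref{Sup} to $\Psi(z)=(z-c(z),\varepsilon z)$, and pass to a subsequence with $\gamma_j\to\gamma_\infty$. The limit $(\gamma_\infty-\gamma_\infty\circ c,\varepsilon\gamma_\infty)$ of $\Psi\circ\gamma_j$ is constant. So $\gamma_\infty$ is constant and the first component vanishes. Therefore $\sup|z-c(z)|\le\varepsilon\sup|z|$ for every $\varepsilon>0$, and $c=\id$.

{\it Step 2: a retraction.} Let $K_1$ be a maximal compact subgroup of $G_1$, and let $\g_1=\mathfrak k+\mathfrak p$ be the Cartan decomposition. We argue as in Vinberg's study of invariant cones \cite{Vi}. For a simple ideal $\mathfrak s\subset\g_1$, the cone $\mathcal C\cap\mathfrak s$ spans a nonzero ideal, so it has interior points in $\mathfrak s$. Averaging one of them over $K_1$ gives an interior point which centralizes $\mathfrak k$. It is nonzero because the cone is pointed. Thus $\mathfrak s$ is noncompact and of Hermitian type.

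Adding positive multiples of these points, we get an interior point $Z$ of $\mathcal C\cap\g_1$ which is central in $\mathfrak k$ and satisfies $(\operatorname{ad}Z)^2=-1$ on $\mathfrak p$. By Step 1, $\exp(2\pi Z)=\id$. For $\lambda=e^{iw}$ with $\operatorname{Im}w\ge0$, put $\lambda\cdot z=e^{wZ}z$. This is a holomorphic action of the multiplicative semigroup $\overline\D\setminus\{0\}$. It is bounded, so it extends holomorphically to $\lambda=0$, with values in $\Omega$ by the maximum principle for $\rho$. The map $R(z)=0\cdot z$ is a holomorphic retraction of $\Omega$ onto the zero set $M$ of $Z$. Hence $M$ is a closed connected submanifold.

{\it Step 3: the map $F$.} A field $\xi\in\mathfrak k$ commutes with $Z$, so it is tangent to $M$. For small $\varepsilon$ we have $Z\pm\varepsilon\xi\in\mathcal C$. Thus both $\xi$ and $i\xi$ are complete on $M$, and $\xi$ vanishes on $M$. Stabilizers are compact, so the stabilizer in $G_1$ of every $m\in M$ is exactly $K_1$. Put $D=G_1/K_1$ and $F(gK_1,m)=gm$. This map is injective, since $K_1$ is its own normalizer.

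The circle $\exp(tZ)$ acts on $\mathfrak p$ by $\cos t+J\sin t$, where $J$ is a complex structure which makes $D$ a Hermitian symmetric space. On $T_m\Omega$ the circle has only weights $e^{ilt}$ with $l\ge0$, because its action extends holomorphically to $\D$. The equivariant map $\xi\mapsto\xi(m)$ therefore sends $\mathfrak p$ into the space of weight one, and $(J\xi)(m)=i\xi(m)$. So $F$ is holomorphic. Realize $D\subset\C^d$ as a bounded circular domain, by the Harish-Chandra embedding. Then $\lambda\cdot F(x,m)=F(\lambda x,m)$ and $R(F(x,m))=m$.

The image $\Sigma$ of $F$ is closed. Indeed, if $F(x_j,m_j)$ converges in $\Omega$, then the symmetries of $D$ at $x_j$ stay in a compact subset of $G_1$, because $G_1$ acts properly. So $x_j$, and then $m_j$, have convergent subsequences. The group $L$ preserves $M$ and satisfies $lF(x,m)=F(x,lm)$. In particular $\Sigma$ is $H$-invariant. By Lemma \ref{Sup}, a bounded holomorphic function which vanishes on $\Sigma$ is identically zero.

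{\it Step 4: the dimension.} Let $\mathcal O_l$ be the space of bounded holomorphic functions on $\Omega$ with $h(\lambda\cdot z)=\lambda^lh(z)$. For any bounded holomorphic function $h$, the Taylor coefficients of $h(\lambda\cdot z)$ in $\lambda$ belong to these spaces. Hence the spaces $\mathcal O_l$, $l\ge0$, together separate points. For $h\in\mathcal O_l$ we have
$$h(F(x,m))=\sum_{|\alpha|=l}h_\alpha(m)x^\alpha,$$
where the $h_\alpha$ are bounded and holomorphic on $M$.

Fix $m_0\in M$. Since $F(\cdot,m_0)$ is an immersion, we can choose $\mathbf h\in\mathcal O_1^d$, among the weight one parts of the coordinate functions, such that $\mathbf h(F(x,m))=A(m)x$ with $\det A(m_0)\ne0$. Put $\delta=(\det A)\circ R$ and $\pi=((\operatorname{adj}A)\circ R)\,\mathbf h$. These are bounded and holomorphic on $\Omega$, and $\pi=\delta x$ on $\Sigma$. For $h\in\mathcal O_l$ the bounded function
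$$\delta^lh-\sum_{|\alpha|=l}(h_\alpha\circ R)\,\pi^\alpha$$
vanishes on $\Sigma$, hence everywhere. So the map $(\pi/\delta,R)$ is injective on $\{\delta\ne0\}$, and $n\le d+\dim M$. Since $F$ is injective, equality holds and $\Sigma$ is open. It is also closed, so $\Sigma=\Omega$. \qed

\subsection{The domain is symmetric}

\begin{prop}
\label{Point}
The manifold $M$ is a point.
\end{prop}
\proof Suppose that $\dim M>0$. Consider the bounded holomorphic map
$$\Psi(x,m)=\Big(\frac{\partial F}{\partial x_1}\wedge\dots\wedge\frac{\partial F}{\partial x_d}(0,m),\ \varepsilon F(\cdot,m)\Big)\in\Lambda^d\C^n\oplus L^2(\tfrac12D,\C^n).$$
(If $d=0$, it is $(1,\varepsilon F(m))$.) Its first component never vanishes. Choose $\varepsilon$ so small that $\sup|\Psi|$ exceeds the supremum of the norm of the second component.

The map $\Psi$ is $G_1$-invariant, so in Lemma \ref{Sup} we may take $\gamma_j\in L$. Pass to a subsequence with $\gamma_j\to\gamma_\infty$. The limit of $\Psi\circ\gamma_j$ is a constant with nonzero first component. This means that $\gamma_\infty(F(x,m))=\beta(x)$ does not depend on $m$, and that $\beta$ is an immersion near $0$. As $\gamma_\infty$ is not an automorphism, $\beta(D)\subset b\Omega$.

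Take $v$ inward at $\beta(0)$, and $O$ as in (\ref{inward}). Choose a ball $U\subset D$ about $0$ such that $\beta$ is an immersion on $U$, $\beta(U)\subset O$, and $v$ is inward at all points of $\beta(U)$. Identify $\Omega$ with $D\times M$. Let $Q_0$ be a closed ball in $W=U\times M$, and put $m_j=\max_{Q_0}|\gamma_j^*v|$. Then $m_j\to\infty$. Otherwise, passing to the limit in $d\gamma_j(\gamma_j^*v)=v$, we would find that $v$ is tangent to $\beta(U)\subset b\Omega$.

By Lemma \ref{Stab}, along a subsequence, $\gamma_j^*v/m_j$ converges on $W$ to a field $Y\not\equiv0$. We have $d\gamma_\infty(Y)=\lim v/m_j=0$, so $Y$ is tangent to the slices $\{x\}\times M$. Choose $x\in U$ such that $Y\not\equiv0$ on $\{x\}\times M$. After multiplying $v$ and $Y$ by the same constant, we have $\nu_{\beta(x)}(v)=-1$.

For $\lambda\in\HH$ the vector $\lambda v$ is inward at $\beta(x)$. Apply Lemma \ref{Stab}(ii) to it, on $U_\lambda\times M$ for a small ball $U_\lambda\subset U$ about $x$. We find that $\lambda Y$ is semicomplete on $\{x\}\times M$.

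Let $Y_0$ be the field on $D\times M$ which is independent of the first variable and equals $Y$ on this slice. Since $\mathcal S$ is closed, $\lambda Y_0\in\mathcal S$ whenever $\re\lambda\ge0$. Thus $-iY_0$ is a nonzero element of $\mathcal C$. It commutes with $\g_1$, so it belongs to $\g_2$. This contradicts (\ref{g2}). \qed

\subsection{The rank is one}

\begin{prop}
\label{Rank}
Let $F:D\to\Omega$ be a biholomorphism, where $D$ is a bounded symmetric domain. Then $D$ has rank one.
\end{prop}
\proof Suppose that the rank is $r\ge2$. We use the following facts \cite{Lo}. The domain $D$ can be taken to be the unit ball of a norm on $\C^n$, with Kobayashi distance $\operatorname{artanh}\|z\|$ from $0$ to $z$. Let $K$ be its compact group of linear automorphisms. In suitable linear coordinates, $D\cap(\C^r\times\{0\})=\D^r$, and $|z_l|<1$ on $D$ for $l\le r$. Every $K$-orbit in $D$ meets $\D^r$, and the rotations of $\D^r$ extend to elements of $K$. At the points of $\D^r$ the Bergman kernel $\mathcal K_D$ satisfies
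\begin{equation}
\label{kernel}
\partial\log\mathcal K_D=\sum_{l=1}^r\frac{p_l\,\overline z_l\,dz_l}{1-|z_l|^2},\qquad p_l>0 .
\end{equation}
Put $e=(1,\dots,1)\in\C^r$ and $\kappa=\sum p_l$.

{\it Step 1: the choice of a disc.} Choose $\tau_z\in\Aut(D)$ with $\tau_z(0)=z$. Let $q(z)$ be the mean of $|F\circ\tau_z-F(z)|^2$ over $\frac12D$. It does not depend on the choice of $\tau_z$, and it equals the mean of $|F\circ\tau_z|^2$ minus $|F(z)|^2$.

The function $\int_K|F(kz)|^2dk$ is bounded, plurisubharmonic and $K$-invariant. So its maximum $\mu(t)$ over $t\overline D$ is attained at $te$. With $r_j=\tanh j$ we have $\tau_{r_je}(\frac12D)\subset r_{j+1}D$, and therefore
$$\int_Kq(r_jke)\,dk\le\mu(r_{j+1})-\mu(r_j).$$
Summing over $j$, we see that $q(r_jke)\to0$ for almost every $k\in K$. By Fubini's theorem, after replacing $F$ by $F\circ k$ for a suitable $k$, we have
\begin{equation}
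\label{shrink}
q(r_jxe)\to0\quad\mbox{for almost every } x\in b\D .
\end{equation}
Put
$$\varphi(\zeta)=F(\zeta e),\qquad g=\kappa^{-1}\sum_{l\le r}p_lz_l\circ F^{-1},\qquad g'=z_1\circ F^{-1}.$$
Both $g$ and $g'$ map $\Omega$ to $\D$ and are left inverses of $\varphi$. Since $r\ge2$, the covectors $\alpha(\zeta)=dg(\varphi(\zeta))$ and $\alpha'(\zeta)=dg'(\varphi(\zeta))$ are linearly independent for every $\zeta$.

Choose a basis of $\C^n$ on which $\alpha(0)$ takes only nonzero values. For some vector $v$ of this basis, there is a set $P\subset b\D$ of positive measure at whose points (\ref{shrink}) and Lemma \ref{Hopf} hold, and the limit $p$ of $\varphi$ satisfies $\nu_p(v)\ne0$.

{\it Step 2: the divergence.} For a holomorphic field $X$ on $\Omega$ put
$$f_X=-\sum_l\frac{\partial X^l}{\partial z_l}-X(\log\mathcal K_\Omega).$$
This function is complex linear in $X$ and transforms naturally under biholomorphisms. If $X\in\mathcal S$, its flow $\Phi_t$ is injective, so $(\mathcal K_\Omega\circ\Phi_t)|\det d\Phi_t|^2\le\mathcal K_\Omega$. Differentiating at $t=0$ gives $\re f_X\ge0$.

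Let $(b_{l\bar m})$ be the Bergman metric. We have $\partial f_X/\partial\overline z_m=-\sum_lX^lb_{l\bar m}$, so $f_X\equiv0$ only if $X=0$. By homogeneity, $\det(b_{l\bar m})$ is a constant multiple of $\mathcal K_\Omega$. One more differentiation therefore gives $\sum b^{l\bar m}\partial_l\partial_{\bar m}f_X=f_X$. By the strong maximum principle, if $X\ne0$ and $f_X$ is real and nonnegative, then $f_X>0$ everywhere.

Computing $f_v$ in $D$ by means of (\ref{kernel}), we get
\begin{equation}
\label{fv}
f_v(\varphi(\zeta))=-B(\zeta)-\frac{\kappa\overline\zeta A(\zeta)}{1-|\zeta|^2}.
\end{equation}
Here $A(\zeta)=\alpha(\zeta)v$, and $B(\zeta)$ is the Euclidean divergence of $F^*v$ at $\zeta e$. Both functions are holomorphic on $\D$, and $A(0)\ne0$. We shall prove the following claim.

\medskip

{\it At every $x\in P$, one of the meromorphic maps $A/B$ and $(\alpha\wedge\alpha')/A^2$ has nontangential limit $0$.}

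\medskip

(The first alternative is excluded if $B\equiv0$.) By the Lusin--Privalov uniqueness theorem, the claim forces $A\equiv0$ or $\alpha\wedge\alpha'\equiv0$, which is a contradiction. In proving it we may rotate $D$ and multiply $v$ by a constant, so that $x=1$ and $\nu_p(v)=-1$.

{\it Step 3: rescaling.} Let $\varepsilon_j\to0+$ be any sequence; we pass to subsequences freely. Choose $\gamma_j\in\Aut(\Omega)$ with $\gamma_j(\varphi(0))=\varphi(1-\varepsilon_j)$. These points are at bounded Kobayashi distance from the sequence $\varphi(r_l)$. So by (\ref{shrink}) every limit of $\gamma_j$ is constant, and $\gamma_j\to p$.

Fix a closed ball $Q_0\subset\Omega$ and put $m_j=\max_{Q_0}|\gamma_j^*v|$. Then $m_j\to\infty$, since $d\gamma_j\to0$. By Lemma \ref{Stab}(i), the fields $Y_j=\gamma_j^*v/m_j$ converge to some $Y\ne0$, and $\lambda Y\in\mathcal S$ for all $\lambda\in\HH$. Hence $f_Y$ is real and positive.

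If $\nu_p(u)=0$, then
\begin{equation}
\label{tang}
\gamma_j^*u/m_j\to0 .
\end{equation}
Otherwise $n_j=\max_{Q_0}|\gamma_j^*u|\ge cm_j$ along a subsequence. The vector $v+\lambda u$ is inward for every $\lambda\in\C$. By Lemma \ref{Stab}(i), the fields $\gamma_j^*(v+\lambda u)/n_j$ converge to $X+\lambda X'\in\mathcal S$, with $X'\ne0$. Then $\re(f_X+\lambda f_{X'})\ge0$ for all $\lambda$, so $f_{X'}\equiv0$, which is impossible. This proves (\ref{tang}) on $Q_0$. It holds on $\Omega$ because the fields $\gamma_j^*(v+u)/m_j$ form a normal family, by the same lemma.

Put
$$\sigma_j(s)=\gamma_j^{-1}(\varphi(1-\varepsilon_js)),\qquad h_j=\frac{1-g\circ\gamma_j}{\varepsilon_j},\qquad h'_j=\frac{1-g'\circ\gamma_j}{\varepsilon_j}.$$
We have $\sigma_j(1)=\varphi(0)$, and $h_j,h'_j$ map $\Omega$ to $\HH$ and take the value $1$ at $\varphi(0)$. So we may assume that $\sigma_j\to\sigma:\HH\to\Omega$, $h_j\to h$ and $h'_j\to h'$. Note that $h(\sigma(s))=s$. For every vector $u$,
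$$\alpha(1-\varepsilon_js)u=-\varepsilon_j\,dh_j(\gamma_j^*u)(\sigma_j(s)),$$
and likewise for $\alpha'$. Put $a=dh(Y)\circ\sigma$. Using (\ref{tang}), and a basis formed by $v$ and vectors in $\ker\nu_p$, we obtain, locally uniformly on $\HH$,
\begin{equation}
\label{lim1}
\frac{A(1-\varepsilon_js)}{\varepsilon_jm_j}\to-a(s),\qquad\frac{(\alpha\wedge\alpha')(1-\varepsilon_js)}{\varepsilon_j^2m_j^2}\to0 .
\end{equation}
Moreover $f_v(\varphi(1-\varepsilon_js))/m_j=f_{Y_j}(\sigma_j(s))\to f_Y(\sigma(s))$. By (\ref{fv}) there is a holomorphic function $b$ on $\HH$ such that
\begin{equation}
\label{lim2}
\frac{B(1-\varepsilon_js)}{m_j}\to-b(s),\qquad b(s)+\frac{\kappa a(s)}{2\re s}=f_Y(\sigma(s))>0 .
\end{equation}

{\it Step 4: the Hopf lemma.} Fix $\lambda\in\HH$. Let $\Phi^j_\tau$ and $\Phi_\tau$ be the flows of $\lambda Y_j$ and $\lambda Y$. Apply (\ref{hopf}) with $u=\lambda v$, $\varepsilon=\varepsilon_j$ and $t=\tau/m_j$, where $\tau>0$. Write $\chi(\varepsilon_js)=1-\varepsilon_js_j$, so that $s_j\to s$. The expression in (\ref{hopf}) equals $\re h_j(\Phi^j_\tau(\sigma_j(s_j)))$. Hence
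$$\re h(\Phi_\tau(\sigma(s)))\ge\re s=\re h(\sigma(s)).$$
Differentiating at $\tau=0$ gives $\re(\lambda a(s))\ge0$ for all $\lambda\in\HH$. So $a$ is real and nonnegative, and therefore constant. By (\ref{lim2}), $b$ is real, so it is constant too. Letting $\re s\to\infty$ shows that $b\ge0$. Finally, $a$ and $b$ are not both zero.

{\it Step 5: proof of the claim.} Put
$$\Theta(\zeta)=\frac{\kappa\overline\zeta A(\zeta)}{\kappa\overline\zeta A(\zeta)+(1-|\zeta|^2)B(\zeta)}.$$
We have shown that every sequence $\varepsilon_j\to0+$ has a subsequence along which (\ref{lim1}) and (\ref{lim2}) hold with constants $a,b\ge0$, not both zero. Along it,
$$\Theta(1-\varepsilon_js)\to\frac{\vartheta}{\vartheta+(1-\vartheta)\re s},\qquad\vartheta=\frac{\kappa a}{\kappa a+2b}\in[0,1].$$

Suppose first that $\Theta(t)\to0$ as $t\to1$ along the radius. Then always $a=0$ and $b>0$. By (\ref{lim1}) and (\ref{lim2}), $A/B\to0$ nontangentially.

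Otherwise $\limsup_{t\to1}|\Theta(t)|>c$ for some $c\in(0,1)$. If $\vartheta\ge c$, the limit function takes at $s=1/2$ the value $2\vartheta/(1+\vartheta)\ge2c/(1+c)>c$. Hence, for all small $\varepsilon$, the inequality $|\Theta(1-\varepsilon)|\ge c$ implies $|\Theta(1-\varepsilon/2)|\ge c$. So there is $\varepsilon_0>0$ with $|\Theta(1-2^{-l}\varepsilon_0)|\ge c$ for all $l\ge0$.

Every sequence tending to $1$ nontangentially can be written as $1-\varepsilon_js_j$, where the $\varepsilon_j$ are among the numbers $2^{-l}\varepsilon_0$ and the $s_j$ lie in a compact subset of $\HH$. For such $\varepsilon_j$ we always have $a>0$. By (\ref{lim1}), $(\alpha\wedge\alpha')/A^2\to0$ nontangentially. This proves the claim and the proposition. \qed

\medskip

\noindent{\bf Proof of Theorem \ref{Main}.} By Lemma \ref{Liou}, property (L) holds. By Propositions \ref{Split} and \ref{Point}, $\Omega$ is biholomorphic to a bounded symmetric domain. By Proposition \ref{Rank} this domain has rank one, so it is the ball. \qed

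\noindent{\bf Proof of Corollary \ref{Cor}.} On a bounded pseudoconvex domain with $C^1$ boundary, the Bergman metric is complete \cite{Oh2}, and there is a complete invariant K\"ahler--Einstein metric \cite{MY}. By the Ahlfors--Schwarz lemma for maps from the ball, the K\"ahler--Einstein volume is at most a constant times the Kobayashi--Eisenman measure. So Theorem \ref{Main} applies in case (a). In case (b), a metric of Poincar\'e type along the divisor of a normal crossing compactification is complete, K\"ahler and of finite volume. \qed

\end{document}
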